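\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cP{\mathcal{P}}
\def\m{\mathfrak{m}}
\def\1{\mathbf{1}}
\def\cp{\mathrm{Cap}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}
\title{\bf Weak and Strong Disorder for a Random Walk\\ among Moving Traps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a random walk on $\Z^d$ which is killed by a Poisson system of independent random walks, and conditioned to survive in a typical realization of these traps. We show that a weak disorder phase exists if and only if $d\ge5$. In dimensions three and four, the quenched and annealed survival exponents differ for every choice of the parameters. In dimension five and higher they agree when the killing is weak, and the conditioned walk then converges to Brownian motion. In dimension one it is superdiffusive. The last two results answer, in these regimes, a question of Athreya, Drewitz and Sun. Our starting point is the cross-term used by Asselah and Schapira to study the capacity of the range, which we carry over to space-time.
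\\

MSC 2020 \emph{subject classifications.} Primary 60K37, 82D60; secondary 60F17.
\end{abstract}

\section{Introduction}
Let $X$ be a continuous-time simple random walk on $\Z^d$ with jump rate $\kappa$, started at the origin, and write $P$ for its law. Place on each site an independent Poisson number of \emph{traps}, with mean $\nu$, and let the traps perform independent simple random walks with jump rate $\rho$. We denote by $\xi_s(y)$ the number of traps at site $y$ at time $s$, and by $\bP$ the law of $\xi$. The walk is killed at rate $\gamma\xi_s(X_s)$. Throughout, the parameters $\kappa,\nu,\rho,\gamma$ belong to $(0,\infty)$. The quenched and annealed survival probabilities are
\[
Z_t^\xi:=E\Big[e^{-\gamma\int_0^t\xi_s(X_s)\,ds}\Big],\qquad Z_t:=\bE[Z^\xi_t].
\]
The corresponding laws of $X$ conditioned on survival up to time $t$ are denoted by $P^\xi_t$ and $P_t$. Thus $P_t^\xi$ is a directed polymer in an environment with long-range correlations in space and in time.

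Drewitz, G\"artner, Ram\'irez and Sun \cite[Theorems 1.1 and 1.2]{DGRS} proved that the limits
\begin{equation}\label{exponents}
\lambda_q:=-\lim_{t\to\infty}\frac1t\log Z^\xi_t\quad(\bP\text{-a.s.}),\qquad
\lambda_a:=-\lim_{t\to\infty}\frac1t\log Z_t
\end{equation}
exist and are deterministic. They also showed that $\lambda_q>0$ in every dimension, while $\lambda_a=0$ when $d\le2$. Jensen's inequality gives $\lambda_q\ge\lambda_a$. To our knowledge it was not known, in any dimension $d\ge3$, whether equality can occur.

Published results on the trajectory concern the annealed law. It is subdiffusive in dimension one \cite{ADS17,Oz}. For $d\ge6$ it satisfies an invariance principle, with a positive diffusion constant when $\gamma$ is small \cite{ADS24}. See also \cite{Jain} for annealed survival among inhomogeneous traps, and \cite{SSSX} for a weak coupling limit of the quenched partition function in dimension one. Among immobile traps the quenched walk is superdiffusive, because it travels far to find a clearing \cite{Sz}. Athreya, Drewitz and Sun \cite[Section 4, Question (4)]{ADS19} ask what can be said about $P_t^\xi$ when the traps move, and in particular whether the walk remains superdiffusive.

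For polymers in an i.i.d.\ environment, the two exponents agree at weak coupling when $d\ge3$ \cite{IS,B}, and they always differ when $d\le2$ \cite{CV,La10}. Here we solve the corresponding problem for moving traps in all dimensions, and we show that the answer to the question on superdiffusivity depends on $d$.

\paragraph{Main results.}
We begin with high dimensions. Set $X^{(t)}:=(X_{st}/\sqrt t)_{0\le s\le1}$, and let $B$ be a standard Brownian motion.

\begin{theorem}\label{thm:weak}
Assume $d\ge5$. There is $\beta_0=\beta_0(d,\kappa,\rho)>0$ such that the following holds whenever $\nu\gamma^2\le\beta_0$. The ratio $Z^\xi_t/Z_t$ converges in $L^2(\bP)$ to an almost surely positive limit, and $\lambda_q=\lambda_a$. Moreover, there is $\sigma>0$ such that for every bounded continuous function $F$ on the Skorokhod space,
\[
E^\xi_t\big[F(X^{(t)})\big]\ \longrightarrow\ E[F(\sigma B)]\qquad\text{in $\bP$-probability, as }t\to\infty.
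\]
\end{theorem}

The restriction on the dimension is sharp.

\begin{theorem}\label{thm:strong}
Assume $d\in\{3,4\}$. Then $\lambda_q>\lambda_a$ for all values of $\kappa,\nu,\rho,\gamma$.
\end{theorem}

Together with \cite{DGRS}, these two theorems show that the exponents agree for some choice of the parameters if and only if $d\ge5$. Our last result treats the line.

\begin{theorem}\label{thm:one}
Assume $d=1$. For all values of $\kappa,\nu,\rho,\gamma$,
\[
P^\xi_t\Big(\sup_{s\le t}|X_s|\le t^{2/3}(\log t)^{-11}\Big)\ \longrightarrow\ 0\qquad\text{in $\bP$-probability, as }t\to\infty.
\]
\end{theorem}

\begin{remark}
We do not determine the order of the quenched displacement when $2\le d\le4$, or when $d\ge5$ and the killing is strong. We also do not claim that the exponent $2/3$ is optimal.
\end{remark}

\paragraph{Our approach.}
Asselah and Schapira \cite{AS} study the deviations of the capacity of the range through the identity
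\begin{equation}\label{intro-dec}
\cp(A\cup B)=\cp(A)+\cp(B)-\chi(A,B),
\end{equation}
which goes back to their work with Sousi \cite{ASS}. They bound the \emph{cross-term} $\chi$ by a double sum of Green's functions. They then obtain a stretched exponential moment for the cross-term of two independent ranges, by freezing one range and restarting the other walk \cite[Section 6.2]{AS}.

Averaging over the traps turns the survival probability of a path into the exponential of a space-time capacity, which also satisfies \eqref{intro-dec}. The cross-term between the past and the future of one path measures the memory of $P_t$. The cross-term between two paths gives the second moment of $Z^\xi_t$. We prove Theorem~\ref{thm:weak} by running the argument of \cite{AS} under $P_t$. This requires a heat kernel bound for that non-Markovian law.

For Theorem~\ref{thm:strong} we use that the cross-term between past and future is a scalar product, so that its exponential is a positive definite kernel. When $d\le4$, this forces the annealed diffusivity to vanish, in the strong sense of an operator norm (Proposition~\ref{prop:slow}). We then conclude by a fractional moment and change of measure argument, as in \cite{La10}. Theorem~\ref{thm:one} is proved by comparing parallel strips, as was done for Brownian polymers in Gaussian environments \cite{BTV,La11}. The fluctuations of the free energy of a strip are bounded below by a coupling in the spirit of \cite{Ch}.

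\paragraph{Heuristics.}
Two diffusive paths of duration $t$, at distance $\sqrt t$ from each other, have a cross-term of order $t^2\cdot t^{-d/2}$. These contributions are summable over dyadic scales exactly when $d\ge5$.

In dimension four the two paths attract each other through an inverse-square potential. By Hardy's inequality, a weak potential of this kind does not bind two Brownian motions. However, a surviving path drags along a region depleted of traps, and this slows it down more and more on large scales. The attraction therefore wins in the end, however weak it is.

In dimension one, the density of traps in a strip of width $R\gg\sqrt t$ fluctuates by $R^{-1/2}$, and barely changes before time $t$. Moving to a better strip gains about $tR^{-1/2}$ and costs at most about $R$. This pays as long as $R\ll t^{2/3}$.

\paragraph{Organization.}
Section~\ref{sec:prelim} introduces the capacity and the associated transfer operators. Theorems~\ref{thm:weak}, \ref{thm:strong} and~\ref{thm:one} are proved in Sections~\ref{sec:weak}, \ref{sec:strong} and~\ref{sec:one} respectively. These three sections can be read independently.

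\section{Preliminaries}\label{sec:prelim}
\subsection{Notation}
We write $\lambda=\lambda_a$. The letters $c,C$ denote positive constants, which may depend on $d$ and on the four parameters unless we say otherwise. The coordinates of $X$ are $X^1,\dots,X^d$, and $(\cF_s)$ is its natural filtration. The letter $Y$ stands for the path of a trap, and $p_u$ for its transition kernel. Recall that
\begin{equation}\label{heat}
p_u(y)\le p_u(0)\le C(1+u)^{-d/2}.
\end{equation}
Let $\m$ be the sum over $y\in\Z^d$ of the laws of a trap started at $y$. This measure is stationary and reversible, and the traps form a Poisson process with intensity $\nu\m$.

We use several times Khas'minskii's inequality. Let $V\ge0$ be an adapted process and $A=\int_0^\infty V_r\,dr$. If $E[\int_a^\infty V_r\,dr\mid\cF_a]\le\alpha$ for all $a$, then
\begin{equation}\label{khas}
E[A^k]\le k!\,\alpha^{k-1}E[A],\qquad k\ge1.
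\end{equation}
Indeed, one orders the $k$ times and integrates out the last one repeatedly. The same holds under $\m$.

\subsection{A space-time capacity}
A \emph{piece} is a path $x$ in $\Z^d$ defined on a bounded time interval. A piece \emph{marks} a trap at rate $\gamma$ while $Y_s=x_s$, and different pieces mark independently. The capacity $\cp(A)$ of a finite union $A$ of pieces is the $\m$-measure of the event that the trap is marked by $A$. By the exponential formula for Poisson processes, the annealed probability that all the pieces of $A$ survive is $e^{-\nu\cp(A)}$. In particular,
\begin{equation}\label{gibbs}
P_t(dX)=Z_t^{-1}e^{-\nu\cp(X[0,t])}P(dX),\qquad 0\le\cp(X[0,t])\le\gamma t.
\end{equation}
The identity \eqref{intro-dec} holds with $\chi(A,B)$ the $\m$-measure of being marked by both $A$ and $B$. For two pieces $x$ and $x'$, counting pairs of marks gives
\begin{equation}\label{cross}
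0\le\chi(x,x')\le\gamma^2\iint p_{|r-s|}(x_r-x'_s)\,dr\,ds.
\end{equation}

For a piece $x$ on $[0,u]$, let $h_x(y)$ be the probability that a trap started at $y$ is marked. Decomposing according to the last mark, we get
\begin{equation}\label{lastmark}
h_x(y)=\int_0^u e_x(r)\,p_r(x_r-y)\,dr,
\end{equation}
where $e_x(r)/\gamma$ is the probability that a trap located at $x_r$ at time $r$ is not marked afterwards. When $d\ge3$, Jensen's inequality and \eqref{heat} yield, uniformly in $x$ and $r$,
\begin{equation}\label{escape}
0<e_0:=\gamma\exp\Big(-\gamma\int_0^\infty p_u(0)\,du\Big)\le e_x(r)\le\gamma.
\end{equation}

\subsection{Transfer operators}\label{sec:op}
We consider the traps as seen from the walk, as in \cite{Re}. Let $\mu$ be the law of $\xi_0$. We denote by $\la\cdot,\cdot\ra$ the scalar product of $L^2(\mu)$, and by $(\cdot,\cdot)$ that of $\ell^2(\Z^d)$. For a function $F$ of $X[0,s]$, set
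\[
K_s[F]f(\eta):=e^{\lambda s}\,\bE E\Big[F(X)\,e^{-\gamma\int_0^s\xi_r(X_r)dr}f\big(\xi_s(X_s+\cdot)\big)\ \Big|\ \xi_0=\eta\Big],\qquad K_s:=K_s[1].
\]
By the Markov property, $K_s[F]K_r[G]=K_{s+r}[F\otimes G]$, where $F\otimes G$ applies $F$ to the increments on $[0,s]$ and $G$ to those on $[s,s+r]$. By reversibility, the adjoint of $K_s[F]$ is obtained by evaluating $F$ at the reversed path $\check X:=(X_{s-r}-X_s)_{r\le s}$. Thus $(K_s)$ is a strongly continuous self-adjoint semigroup, and $Z_t=e^{-\lambda t}\la1,K_t1\ra$. Given $X$, both $\xi_0$ and $\xi_s(X_s+\cdot)$ have law $\mu$. Hence
\begin{equation}\label{crude}
\|K_s[F]\|\le e^{\lambda s}E|F|.
\end{equation}
Note also that $\|K_s[F]\|\le\|K_s[G]\|$ when $|F|\le G$.

\begin{lemma}\label{lem:top}
Let $S$ be a bounded self-adjoint operator on $L^2(\mu)$ which preserves positivity. Then $\|S\|$ belongs to the support of the spectral measure of the function $1$. In particular, $\|K_s\|=1$.
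\end{lemma}
\begin{proof}
Since $|\la f,Sf\ra|\le\la|f|,S|f|\ra$, the nonnegative operator $S':=S+\|S\|$ has norm $2\|S\|$. For bounded $f$ we have $\la f,(S')^nf\ra\le\|f\|_\infty^2\la1,(S')^n1\ra$ for all $n$. So the spectral measure of $f$ does not extend to the right of that of $1$. Bounded functions are dense, which gives the first claim. The second follows because $K_s\ge0$ and $\la1,K_s^n1\ra^{1/n}\to1$, by \eqref{exponents}.
\end{proof}

\begin{lemma}\label{lem:tilt}
For $T>0$, $\theta\in\R$ and every integer $n\ge1$,
\begin{equation}\label{berger}
\big\|K_{nT}[e^{\theta X^1_{nT}}]\big\|\le2\,\big\|K_T[\cosh(\theta X_T^1)]\big\|^n.
\end{equation}
Moreover, for each $j\ge1$ there is $C_j$ such that $\|K_s[|X_s|^j]\|\le C_j(1+s)^{j/2}$ for all $s\ge0$.
\end{lemma}
\begin{proof}
The operator $A:=K_T[e^{\theta X^1_T}]$ preserves positivity, and its symmetric part is $K_T[\cosh(\theta X^1_T)]$. So the numerical radius $w(A):=\sup_{\|f\|=1}|\la f,Af\ra|$, taken over complex $f$, is at most the norm of this symmetric part. Berger's power inequality $w(A^n)\le w(A)^n$, see \cite{Pe}, and the bound $\|A^n\|\le2w(A^n)$ give \eqref{berger}.

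Taking $T=1$ and using \eqref{crude}, we get $\|K_s[e^{\theta X^1_s}]\|\le Ce^{C\theta^2s}$ for $|\theta|\le1$ and $s\ge0$. Choose $\theta=\pm(1+s)^{-1/2}$ and use the lattice symmetries to obtain the second claim.
\end{proof}

For $h\in\ell^1(\Z^d)$, define the exponential vector
\[
\mathcal E_h(\eta):=e^{\nu\sum_yh(y)}\prod_y(1-h(y))^{\eta(y)}.
\]
These functions span a dense subspace of $L^2(\mu)$, and
\begin{equation}\label{expvec}
\la\mathcal E_h,\mathcal E_{h'}\ra=e^{\nu(h,h')}.
\end{equation}
Let $x$ be a piece starting at the origin at time $0$. Its survival probability given $\xi_0$ is
\[
\pi_x:=e^{-\nu\cp(x)}\mathcal E_{h_x}.
\]
With $\oplus$ denoting concatenation, we have
\begin{equation}\label{concat}
K_s[F]\pi_x=e^{\lambda s}E\big[F(X)\,\pi_{X[0,s]\oplus x}\big].
\end{equation}
When $h=h_x$ and $h'=h_{x'}$, the scalar product $(h,h')$ in \eqref{expvec} is the cross-term between the two halves of a path with future $x$ and reversed past $x'$.

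Finally, in the absence of killing,
\[
\bE E\big[\mathcal E_h(\xi_0)\,\mathcal E_{h'}(\xi_t(X_t+\cdot))\big]
=E\exp\Big(\nu\sum_{y,y'}h(y)p_t(y'+X_t-y)h'(y')\Big)\longrightarrow1 .
\]
So the stationary Markov process $\xi_t(X_t+\cdot)$ is mixing. The same computation shows that $\xi_t$ is mixing.

\section{Dimension five and higher}\label{sec:weak}
In this section $d\ge5$ and $\beta:=\nu\gamma^2\le1$. By \eqref{intro-dec} and \eqref{gibbs}, the ratio $W_t:=Z^\xi_t/Z_t$ satisfies
\begin{equation}\label{second}
\bE\big[W_tE_t^\xi[F]\cdot W_{t'}E^\xi_{t'}[G]\big]=E_t\otimes E_{t'}\big[F(X)G(X')\,e^{\nu\chi(X,X')}\big].
\end{equation}
We first bound the exponential moments of the cross-term on the right-hand side.

\subsection{Exponential moment of the cross-term}
In this subsection, constants depend only on $d$, $\kappa$ and $\rho$. Since $\int_0^\infty u\,p_u(0)\,du<\infty$, the bound \eqref{cross} gives
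\[
\nu\chi(X[0,a],X[a,t])\le C\qquad\text{for every path and all }a\le t.
\]
Thus \eqref{intro-dec} has the following two consequences:
\begin{gather}
Z_{s+r}\le CZ_sZ_r,\label{submult}\\
P_t\big((X_{a'+s}-X_{a'})_{s\le u}\in\cdot\mid\cF_a\big)\le C\,P_u(\cdot),\qquad a\le a'\le t-u.\label{quasi}
\end{gather}

The next proof expands the self-attraction of the path over a Poisson process of intervals. This device comes from the work of Mukherjee and Varadhan on the polaron \cite{MV}.

\begin{lemma}\label{lem:local}
For all $t\ge0$ and $y\in\Z^d$, one has $P_t(X_t=y)\le C(1+t)^{-d/2}$.
\end{lemma}
\begin{proof}
We may assume that $t$ is large. For a marked trap, the number of marks exceeds by one the number of pairs of consecutive marks. Therefore
\[
\cp(X[0,t])=\gamma t-\gamma^2\iint_{0<s<r<t}q_{s,r}\,ds\,dr,
\]
where $q_{s,r}$ is the probability that a trap located at $X_s$ at time $s$ is at $X_r$ at time $r$, and is not marked in between. It depends only on the increments of $X$ on $[s,r]$, and $0\le q_{s,r}\le p_{r-s}(0)$.

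Set $l=t^{2/3}$. The pairs with $r-s>l$ contribute at most $Ctl^{1-d/2}\le C$ to the double integral. Hence $P_t\le C\widetilde P$, where $\widetilde P$ has density proportional to $\exp(\beta\iint_{r-s\le l}q_{s,r})$ with respect to $P$.

Sample $X$ from $\widetilde P$. Given $X$, let $\Gamma$ be a Poisson process of intervals $[s,r]\subset[0,t]$ with intensity $\beta q_{s,r}\1\{r-s\le l\}\,ds\,dr$. The normalization of this Poisson law cancels the density of $\widetilde P$. So, given $\Gamma$, the law of $X$ is $P$ reweighted by $\prod_{[s,r]\in\Gamma}q_{s,r}$. Let $U\subset[0,t]$ be the set not covered by $\Gamma$. The increments of $X$ over $U$ are then those of a free walk, independent of the other increments. Consequently
\[
\widetilde P(X_t=y\mid\Gamma)\le C(1+|U|)^{-d/2}.
\]

Given $X$, the process $\Gamma$ is dominated by a Poisson process with intensity $p_{r-s}(0)\1\{r-s\le l\}\,ds\,dr$. For the latter, each point is uncovered with probability at least $\exp(-\int_0^\infty u\,p_u(0)\,du)>0$. Moreover, if we cut $[0,t]$ into blocks of length $l$, the uncovered lengths of the even blocks are independent. Hoeffding's inequality gives $\widetilde P(|U|\le ct)\le Ce^{-ct/l}$, and the lemma follows.
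\end{proof}

For $L\ge1$, let $\chi_L$ be the cross-term of the restrictions of the two pieces to $[0,L]$.

\begin{proposition}\label{prop:exp}
There is $\beta_0\in(0,1]$ such that for $\beta\le\beta_0$, all $t,t'\ge L\ge1$, and every piece $x$ on $[0,t']$,
\[
E_t\big[e^{3\nu\chi(X,x)}\big]\le2,\qquad
E_t\big|e^{\nu\chi(X,x)}-e^{\nu\chi_L(X,x)}\big|\le CL^{1-d/4}.
\]
\end{proposition}
\begin{proof}
Set $V_r:=\int_0^{t'}p_{|r-s|}(X_r-x_s)\,ds$, so that $\nu\chi\le\beta\int_0^tV_r\,dr$ by \eqref{cross}. By \eqref{heat}, \eqref{quasi} and Lemma~\ref{lem:local}, for $a\le r\le t$,
\begin{equation}\label{smear}
E_t\big[p_u(X_r-y)\mid\cF_a\big]\le C\big(1+\max(u,r-a)\big)^{-d/2}.
\end{equation}
Since $d>4$, it follows that
\[
E_t\Big[\int_a^tV_r\,dr\ \Big|\ \cF_a\Big]\le C\int_a^\infty\!\!\int_\R(1+|r-s|+r-a)^{-d/2}\,ds\,dr\le C.
\]
The first bound now follows from \eqref{khas}.

Next, $\chi-\chi_L$ is nonnegative, and is at most the integral in \eqref{cross} restricted to $\max(r,s)>L$. So \eqref{smear} with $a=0$ gives $E_t[\nu(\chi-\chi_L)]\le CL^{2-d/2}$. Finally,
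\[
e^{\nu\chi}-e^{\nu\chi_L}\le\nu(\chi-\chi_L)e^{\nu\chi}\le\big(\nu(\chi-\chi_L)\big)^{1/2}e^{3\nu\chi/2},
\]
and we conclude by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Forgetting the beginning of the path}
We need to know that under $P_t$ the rescaled path is asymptotically independent of its beginning. The unconditional invariance principle is in \cite{ADS24} for $d\ge6$. We prove the version we need by the method of Kipnis and Varadhan \cite{KV}, which Betz and Spohn \cite{BS} applied to Gibbs measures on Brownian paths.

\begin{lemma}\label{lem:annealed}
There is $\sigma>0$ such that the following holds for every $L\ge0$. As $t\to\infty$, the density of $X[0,L]$ under $P_t$ with respect to $P$ converges pointwise and boundedly. Moreover, for every piece $x$ on $[0,L]$ starting at the origin, the law of $X^{(t)}$ under $P_t(\,\cdot\mid X[0,L]=x)$ converges to that of $\sigma B$.
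\end{lemma}
\begin{proof}
Iterating \eqref{submult} gives $Z_t\ge ce^{-\lambda t}$, that is, $\la1,K_t1\ra\ge c$. So $1$ is an eigenvalue of $K_1$. The unkilled process is mixing and the killing weight is almost surely positive, hence $K_1$ is irreducible. By the Perron--Frobenius theorem \cite[Theorem XIII.43]{RS}, the eigenvalue $1$ is simple and has a unit eigenvector $\varphi>0$. By the spectral theorem,
\begin{equation}\label{ground}
K_tf\longrightarrow\la f,\varphi\ra\varphi\qquad\text{for every }f\in L^2(\mu).
\end{equation}
The density of $X[0,L]$ at $x$ is $e^{\lambda L}\la\pi_{\check x},K_{t-L}1\ra/\la1,K_t1\ra$, which proves the first claim.

Let $Q$ be the Doob transform by $\varphi$ of the killed process, so that $Q[F]=\la\varphi,K_s[F]\varphi\ra$ for functions $F$ of $X[0,s]$. Put $u=t^{1/3}$. Given $X[0,L]=x$, the law of the increments on $[L+u,t-u]$ is proportional to
\[
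F\longmapsto\la K_u\pi_{\check x},K_{t-L-2u}[F]K_u1\ra.
\]
By \eqref{ground}, it is within $o(1)$ of $Q$ in total variation. By \eqref{quasi} and \eqref{gibbs}, the increments on $[L,L+u]$ and on $[t-u,t]$ each have density at most $Ce^{\nu\gamma u}$ with respect to $P$. So these two intervals contain $O(u)$ jumps with probability tending to one. It thus suffices to prove the invariance principle under $Q$.

Under $Q$, the sequence $\eta_n:=\xi_n(X_n+\cdot)$ is a stationary, reversible and ergodic Markov chain. By \eqref{crude}, $\sup_{s\le1}|X_s|$ has all moments, so we may restrict to integer times. Let $b(\eta):=Q[X_1\mid\eta_0=\eta]$. Time reversal exchanges $\eta_0$ and $\eta_1$ and changes the sign of $X_1$. Therefore, for square integrable $f$,
\[
\big|Q[b(\eta_0)f(\eta_0)]\big|=\tfrac12\big|Q[X_1(f(\eta_0)-f(\eta_1))]\big|\le C\,Q\big[(f(\eta_1)-f(\eta_0))^2\big]^{1/2}.
\]
Under this condition, \cite[Theorem 1.3]{KV} writes $\sum_{k<n}b(\eta_k)$ as a martingale plus a remainder. The martingale increments are a square integrable function of $(\eta_{k-1},\eta_k)$, and the maximum of the remainder up to time $n$ is $o(\sqrt n)$ in probability.

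Since $X_n-\sum_{k<n}b(\eta_k)$ is a martingale too, $X_n$ equals, up to this remainder, a martingale with stationary square integrable increments. Their conditional covariance is a function of $\eta_{n-1}$. The ergodic theorem and the martingale invariance principle \cite{HH} give convergence to a Brownian motion. Its covariance matrix is $\sigma^2I$ by the lattice symmetries of $P_t$, and $\sigma>0$ by Lemma~\ref{lem:local}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weak}}
Assume $\beta\le\beta_0$. By Proposition~\ref{prop:exp}, replacing $\chi$ by $\chi_L$ in \eqref{second} produces an error $O(L^{1-d/4})$ for bounded $F$ and $G$, uniformly in $t,t'\ge L$. Note that $\chi_L\le\gamma L$.

Take first $F=G=1$. The first claim of Lemma~\ref{lem:annealed} shows that $\bE[W_tW_{t'}]$ converges as $t,t'\to\infty$. So $W_t$ converges in $L^2$ to some $W$ with $\bE[W]=1$.

Let $\tau$ be the unit time shift of $\xi$. Keeping the walk at the origin until time one, and using $Z_{t+1}\le Z_t$, we obtain in the limit
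\[
W\ge e^{-\kappa-\gamma\int_0^1\xi_s(0)ds}\;W\circ\tau.
\]
Hence $\{W\circ\tau>0\}\subset\{W>0\}$ almost surely. These two events have the same probability, so $\{W>0\}$ is invariant. By mixing, it has probability one. In particular $t^{-1}\log W_t\to0$ in probability, and $\lambda_q=\lambda_a$.

Now let $F$ be bounded and continuous, with $E[F(\sigma B)]=0$. By Lemma~\ref{lem:annealed} and dominated convergence,
\[
\Big|E_t\otimes E_t\big[F(X^{(t)})F(X'^{(t)})e^{\nu\chi_L}\big]\Big|\le e^{\nu\gamma L}\Big(E_t\big|E_t[F(X^{(t)})\mid\cF_L]\big|\Big)^2\longrightarrow0.
\]
Letting $L\to\infty$ afterwards, \eqref{second} shows that $W_tE^\xi_t[F(X^{(t)})]\to0$ in $L^2(\bP)$. Since $W_t\to W>0$, the theorem follows.\qed

\section{Dimensions three and four}\label{sec:strong}
In this section $d\in\{3,4\}$. The main step is to show that diffusive displacements have a negligible annealed weight, whatever the initial distribution of the traps in $L^2(\mu)$.

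\begin{proposition}\label{prop:slow}
For every $L\ge1$ and all sufficiently large $T$,
\[
\big\|K_s\big[e^{\pm LX^i_s/\sqrt T}\big]\big\|\le6,\qquad0\le s\le T,\quad1\le i\le d.
\]
\end{proposition}

We first deduce the theorem from it, and prove the proposition in Section~\ref{sec:slow}.

\subsection{Proof of Theorem \ref{thm:strong}}
We choose successively a large $M$, a small $\delta$, a large $L$ and a large $T$. The constants $c,C$ below depend on none of them. Set $R:=\lceil\sqrt{\delta T}\rceil$, so that $\delta T\le R^2\le2\delta T\le T/4$.

For a sequence $\mathbf z=(z_0=0,z_1,\dots,z_n)$ in $\Z^d$, let $Z_{\mathbf z}$ be the contribution to $Z^\xi_{nT}$ of the paths with $X_{iT}\in Rz_i+[0,R)^d$ for all $i$. Define
\[
V(r,y):=\frac M{R^2T}\,\1\{|y-Rz_i|_\infty\le3R\}\qquad\text{for }iT\le r<(i+1)T,\ i<n,
\]
and $V=0$ after time $nT$. Set
\[
\Phi(Y):=\int V(r,Y_r)\,dr,\qquad A_{\mathbf z}:=\int\sum_yV(r,y)(\xi_r(y)-\nu)\,dr .
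\]

From any space-time point, the expected future contribution to $\Phi$ is at most
\[
\frac M{R^2T}\int_0^\infty\min(1,CR^du^{-d/2})\,du\le\frac{CM}T\le\frac12 .
\]
Also $\m(\Phi)\le CnMR^{d-2}$. By \eqref{khas}, and since $d\le4$,
\begin{equation}\label{variance}
\nu\,\m(e^\Phi-1-\Phi)\le Cn\,\frac{M^2R^{d-2}}T\le CM^2\delta\,n\le n,
\end{equation}
once $\delta$ is small enough. In particular,
\begin{equation}\label{cost}
\bE\big[e^{-A_{\mathbf z}}\big]=\exp\big(\nu\,\m(e^{-\Phi}-1+\Phi)\big)\le e^n .
\end{equation}

Fix now a path $X$ compatible with $\mathbf z$. By the exponential formula and \eqref{variance},
\begin{align*}
\bE\Big[e^{A_{\mathbf z}-\gamma\int_0^{nT}\xi_s(X_s)ds}\Big]
&=\exp\Big(\nu\,\m\big(e^\Phi\1\{\text{not marked}\}-1-\Phi\big)\Big)\\
&\le\exp\Big(-\nu\cp(X[0,nT])+n-\nu\,\m(\Phi;\ \text{marked})\Big).
\end{align*}
For each time $r$ in the integral defining $\Phi$, we keep only the marks occurring after $r$. Then \eqref{lastmark} and \eqref{escape} give
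\[
\m(\Phi;\ \text{marked})\ge e_0\iint_{0<r<s<nT}\sum_yV(r,y)\,p_{s-r}(X_s-y)\,dr\,ds.
\]
Call the block $[iT,(i+1)T]$ \emph{calm} if $|X_s-X_{iT}|_\infty\le R$ for at least half of its times $s$. For such a time $s\ge iT+R^2$ and for $r\in[s-R^2,s]$, the sum over $y$ is at least $cM/(R^2T)$. So each calm block contributes at least $cM$ to $\nu\,\m(\Phi;\text{ marked})$. Using the composition rule for the transfer operators, we obtain
\begin{equation}\label{gain}
\bE\big[e^{A_{\mathbf z}}Z_{\mathbf z}\big]\le e^{n-\lambda nT}\prod_{i<n}a(z_{i+1}-z_i),
\end{equation}
where
\[
a(z):=\big\|K_T\big[e^{-cM\1\{[0,T]\text{ is calm}\}}\,\1\{|X_T-Rz|_\infty\le R\}\big]\big\|.
\]

Apply Proposition~\ref{prop:slow} with $L/\sqrt\delta$ in place of $L$. For large $T$, it gives
\[
\big\|K_T[\1\{|X_s|_\infty\ge jR\}]\big\|\le12d\,e^{-Lj},\qquad s\le T,\ j\ge0 .
\]
The indicator that $[0,T]$ is not calm is at most $\frac2T\int_0^T\1\{|X_s|_\infty\ge R\}\,ds$. Therefore
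\[
a(z)\le\min\big(e^{-cM}+Ce^{-L},\ Ce^{-L(|z|_\infty-1)}\big).
\]
We can thus choose $M$ and $L$ such that $\sum_za(z)^{1/2}\le e^{-2}$. The Cauchy--Schwarz inequality, \eqref{cost} and \eqref{gain} now yield
\[
\bE\big[(Z^\xi_{nT})^{1/2}\big]\le\sum_{\mathbf z}\bE\big[e^{-A_{\mathbf z}}\big]^{1/2}\,\bE\big[e^{A_{\mathbf z}}Z_{\mathbf z}\big]^{1/2}\le e^{-n-\lambda nT/2}.
\]
By Markov's inequality and \eqref{exponents}, $\lambda_q\ge\lambda_a+1/T$.\qed

\subsection{Proof of Proposition \ref{prop:slow}}\label{sec:slow}
By symmetry it suffices to treat $X^1$. Let $\cC$ be the cone of functions $\int\pi_x\,w(dx)$, where $w$ is a finite positive measure on pieces of bounded duration starting at the origin at time $0$. It contains $1$, and by \eqref{concat} it is stable under $K_s[F]$ for integrable $F\ge0$. For an integer $T\ge1$, set
\[
D_T:=K_T[(X^1_T)^2],\qquad J_T:=K_T[X^1_T]=-J_T^*,
\]
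and
\[
v(T):=\lim_{\varepsilon\downarrow0}\ \sup\big\{\la\psi,D_T\psi\ra:\ \psi\in\cC,\ \|\psi\|=1,\ \|K_1\psi-\psi\|\le\varepsilon\big\}.
\]
By Lemma~\ref{lem:top}, the supremum is over a nonempty set, since it contains $K_n1/\|K_n1\|$ for large $n$.

\emph{Step 1: it suffices to show that $\inf_Tv(T)/T=0$.}
Fix an integer $T_0$, and put $S_\theta:=K_{T_0}[\cosh(\theta X^1_{T_0})]$. Then $\|S_\theta\|\ge1$, and by \eqref{crude},
\[
S_\theta=K_{T_0}+\tfrac12\theta^2D_{T_0}+O(\theta^4)\qquad\text{in norm, as }\theta\to0.
\]
By Lemma~\ref{lem:top}, normalizing $(S_\theta+\|S_\theta\|)^n1$ for large $n$ gives a unit vector $\psi_\theta\in\cC$ with $\la\psi_\theta,S_\theta\psi_\theta\ra\ge\|S_\theta\|-\theta^4$. It follows that $\la\psi_\theta,K_{T_0}\psi_\theta\ra\to1$. Hence $\|K_1\psi_\theta-\psi_\theta\|\to0$ by the spectral theorem, and
\[
\|S_\theta\|\le1+\tfrac12\theta^2v(T_0)+o(\theta^2).
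\]
Suppose that $v(T_0)\le T_0/L^2$, and take $\theta=\pm L/\sqrt T$. For large $T$ we get $\|S_\theta\|\le e^{T_0/T}$. Write $s=nT_0+s'$ with $0\le s'<T_0$. By \eqref{berger}, the first $nT_0$ units of time contribute a factor at most $2e$ to the norm. By \eqref{crude}, the last $s'$ units contribute $1+o(1)$. This proves the proposition, given that $\inf_Tv(T)/T=0$.

\emph{Step 2: a positive diffusivity would produce a Brownian limit.}
We have $D_{2T}=D_TK_T+K_TD_T+2J_T^2$. Thus, for unit vectors $\psi$ and fixed $T$,
\begin{equation}\label{doubling}
\la\psi,D_{2T}\psi\ra=2\la\psi,D_T\psi\ra-2\|J_T\psi\|^2+o(1)\qquad\text{as }\|K_1\psi-\psi\|\to0.
\end{equation}
So $v(2^k)/2^k$ is nonincreasing. Assume, for a contradiction, that its limit $v_*$ is positive.

For $T=2^k$, choose a unit vector $\psi=\psi_k\in\cC$ which nearly attains $v(2T)$, with $\|K_1\psi-\psi\|$ small enough. By \eqref{doubling}, we can arrange that as $k\to\infty$,
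\begin{equation}\label{choice}
\sup_{u\le kT}\|K_u\psi-\psi\|\to0,\qquad\frac{\la\psi,D_T\psi\ra}T\to v_*,\qquad\frac{\|J_T\psi\|^2}T\to0.
\end{equation}
Use \eqref{concat} to write $K_{kT}\psi/\|K_{kT}\psi\|=\int\pi_x\,w(dx)$, and define the probability measure
\[
Q_k(dx^+,dx^-):=\la\pi_{x^+},\pi_{x^-}\ra\,w(dx^+)\,w(dx^-).
\]
Glue the two pieces by setting $X_{\pm r}:=x^\pm_r$. The increments of $X$ on $[-kT,kT]$ then have law proportional to $F\mapsto\la\psi,K_{2kT}[F]\psi\ra$. So, if $F$ depends on the increments in a subinterval of length $u$,
\begin{equation}\label{stationary}
Q_k[F]=\la\psi,K_u[F]\psi\ra+o\big(\|K_u[F]\|\big).
\end{equation}

Set $\Delta_i:=(X^1_{iT}-X^1_{(i-1)T})/\sqrt T$. By Lemma~\ref{lem:tilt}, these variables have bounded moments of every order. Along a subsequence, $(\Delta_i)_{i\in\Z}$ therefore converges in law. By \eqref{choice} and \eqref{stationary}, the limit is stationary with second moment $v_*$. It is a sequence of martingale differences, because for bounded $G$,
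\[
\big|Q_k[G(\Delta_{i-j},\dots,\Delta_{i-1})\Delta_i]\big|\le\|G\|_\infty\,\|J_T\psi\|/\sqrt T+o(1)\longrightarrow0.
\]
Invariant events are almost surely measurable with respect to the past. So almost every ergodic component of the limit is again a sequence of martingale differences, with some variance $\Sigma$, and the mean of $\Sigma$ is $v_*$.

We apply the martingale invariance principle to each component, and then use a diagonal argument. This gives integers $n_k\to\infty$, with $n_k=o(k)$, such that for $s:=n_kT$ and along a subsequence,
\begin{equation}\label{limitBM}
\big(\omega_r\big)_{r\in\R}:=\big(X^1_{rs}/\sqrt s\big)_{r\in\R}\ \Longrightarrow\ \big(\sqrt\Sigma\,B_r\big)_{r\in\R}
\end{equation}
in finite-dimensional distributions under $Q_k$. Here $B$ is a two-sided real Brownian motion independent of $\Sigma$. Rounding $rs$ to a multiple of $T$ causes an error $O(n_k^{-1/2})$ in $L^2$, by Lemma~\ref{lem:tilt}.

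\emph{Step 3: the cross-term couples the past and the future.}
Let $\ell(y):=s^{-1}\1\{|y|\le\sqrt s\}$ and $\Psi(x):=(\ell,h_x)$. Since $d\le4$, we have $(\ell,\ell)\le Cs^{d/2-2}\le C$. By \eqref{lastmark},
\begin{equation}\label{Psi}
\Psi(x)=\frac1s\int e_x(r)\sum_{|y|\le\sqrt s}p_r(x_r-y)\,dr\le\frac Cs\int_0^\infty\min\big(1,(s/r)^{d/2}\big)\,dr\le C.
\end{equation}
Given a bounded function $\Phi$ of a piece, consider the two vectors
\[
\int\Phi(x)\,\pi_x\,w(dx)\qquad\text{and}\qquad\int e^{-\nu\cp(x)}\big(\mathcal E_{h_x+\ell}-\mathcal E_{h_x}\big)\,w(dx).
\]
By \eqref{expvec}, the first has squared norm $Q_k[\Phi(x^+)\Phi(x^-)]$. The second has norm at most
\[
1+Q_k\big[e^{\nu(\Psi(x^+)+\Psi(x^-)+(\ell,\ell))}\big]^{1/2}\le C.
\]
Their scalar product is $Q_k[\Phi(x^+)U]$, where $U:=e^{\nu\Psi(x^+)}-1$. Hence
\begin{equation}\label{RP}
\big|Q_k[\Phi(x^+)\,U]\big|\le C\,Q_k\big[\Phi(x^+)\Phi(x^-)\big]^{1/2}.
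\end{equation}

We also need two bounds on $U$, which is comparable to $\Psi(x^+)$. Let $u\in(0,1)$ be fixed. By Lemma~\ref{lem:tilt}, $Q_k(|X_r|>\sqrt s/2)\le Cu$ for $r\le us$ and large $k$. So with probability at least $1-Cu$, the path is within distance $\sqrt s/2$ of the origin for half of the times in $[0,us]$. At these times the sum in \eqref{Psi} is at least $c$. By \eqref{escape},
\begin{equation}\label{Ulow}
Q_k(U<cu)\le Cu.
\end{equation}
In the other direction, fix $H\ge1$. In \eqref{Psi}, bound the sum by Chebyshev's inequality for $r\le Hs$, and by \eqref{heat} for $r>Hs$. This gives
\begin{equation}\label{Uup}
U\le C\int_0^H\phi(\omega_r)\,dr+CH^{1-d/2},\qquad\phi(z):=\min\Big(1,\frac H{(|z|-1)_+^2}\Big).
\end{equation}

\emph{Step 4: contradiction.}
Write $\mathbf E$ for expectation under the limit law in \eqref{limitBM}. Under this law, $\Sigma$ is the quadratic variation of $\omega$ on $[0,1]$. Since $v_*>0$, there are $0<a<b$ such that $f:=\1\{a\le\Sigma\le b\}$ has mean $p>0$. For $\theta>0$, set
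\[
g:=f\cdot\exp\big(\theta\omega_H-\tfrac12\theta^2\Sigma H\big).
\]
Then $f$ and $g$ are square integrable functions of $\omega[0,H]$, and $\mathbf E[f-g\mid\Sigma]=0$. Approximate them, within $\varepsilon\le p/4$ in $L^2$, by bounded continuous functions $f'$ and $g'$ of finitely many coordinates in $[0,H]$, with $0\le f'\le1$ and $g'\ge0$.

Take $\Phi=f'-g'$ in \eqref{RP}. Given $\Sigma$, the two halves of the limit process are independent and have the same law. Therefore
\[
\lim_kQ_k[\Phi(x^+)\Phi(x^-)]=\mathbf E\big[\mathbf E[\Phi\mid\Sigma]^2\big]\le4\varepsilon^2,
\]
and thus
\begin{equation}\label{close}
\limsup_k\big|Q_k[f'U]-Q_k[g'U]\big|\le C\varepsilon.
\end{equation}

On the one hand, choose $u$ in \eqref{Ulow} such that $Cu\le p/2$. This shows that $\liminf_kQ_k[f'U]\ge c_1$, for some $c_1>0$ independent of $H$, $\theta$ and $\varepsilon$. On the other hand, \eqref{Uup} gives
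\[
\limsup_kQ_k[g'U]\le C\int_0^H\mathbf E[g\,\phi(\omega_r)]\,dr+CH^{1-d/2}+CH\varepsilon.
\]
By Girsanov's formula, weighting by $g$ gives $\omega$ the drift $\theta\Sigma\ge\theta a$ on $[0,H]$. So the integral tends to zero as $\theta\to\infty$. Choosing $H$ large, then $\theta$ large, and then $\varepsilon$ small contradicts \eqref{close}. Hence $v_*=0$, and the proof is complete.\qed

\section{Dimension one}\label{sec:one}
In this section $d=1$ and $R:=\lceil t^{2/3}(\log t)^{-11}\rceil$. An event for the traps is called \emph{likely} if its probability tends to one as $t\to\infty$. The number of traps visiting a given site during a unit of time is Poisson with bounded mean. So the following event is likely:
\begin{equation}\label{occupation}
\xi_s(y)\le\log t\qquad\text{for all }s\le t,\ |y|\le t.
\end{equation}

For $x\in\Z$, let $\xi^x$ count only the traps started in $[x-2R,x+2R]$. Define the free energy of the strip around $x$ by
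\[
H_x:=\log\sum_{|y-x|\le R}E_{R,y}\Big[e^{-\gamma\int_R^t\xi^x_s(X_s)ds};\ |X_s-x|\le R\text{ for all }s\in[R,t]\Big],
\]
where under $E_{R,y}$ the walk starts from $y$ at time $R$. The variables $(H_x)_{x\in5R\Z}$ are i.i.d. Set $D:=3\gamma R\log t$.

\begin{proposition}\label{prop:anti}
As $t\to\infty$, one has $\sup_{u\in\R}\bP(u-D\le H_0\le u)\to0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Fix $m\ge1$. Since $R\ge t^{3/5}$ for large $t$, it is likely that $\xi^x=\xi$ on $[0,t]\times[x-R,x+R]$ for each $x\in\{0,5R,\dots,5mR\}$. Assume this and \eqref{occupation}. The paths confined to $[-R,R]$ then contribute at most $e^{H_0}$ to $Z^\xi_t$.

For $|y|\le(5m+1)R$, the walk goes monotonically from $0$ to $y$ during $[0,R]$ with probability at least $e^{-C_mR}$. It survives this journey with probability at least $e^{-\gamma R\log t}$. So, with $H^*:=\max_{1\le j\le m}H_{5jR}$ and for large $t$,
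\[
P^\xi_t\Big(\sup_{s\le t}|X_s|\le R\Big)\le\exp\big(H_0-H^*+2\gamma R\log t\big).
\]
The right-hand side is at most $e^{-\gamma R\log t}$ unless $H_0\ge H^*-D$. Since $H^*$ is independent of $H_0$, Proposition~\ref{prop:anti} gives
\[
\bP(H_0\ge H^*-D)\le\bP(H_0>H^*)+o(1)\le\frac1{m+1}+o(1).
\]
Letting $m\to\infty$ finishes the proof.
\end{proof}

To prove Proposition~\ref{prop:anti}, we show that removing a small fraction of the traps raises $H_0$ substantially. Let $(Y^j)$ be the traps counted by $\xi^0$, and let $\cP$ be the probability measure on paths whose partition function is $e^{H_0}$. Set
\[
L(X,Y):=\int_R^t\1\{X_s=Y_s\}\,ds,\qquad w_j:=\gamma\,\cP[L(X,Y^j)].
\]
By Jensen's inequality, removing a set $I$ of traps increases $H_0$ by at least $\sum_{j\in I}w_j$.

\begin{lemma}\label{lem:collisions}
Uniformly over trap densities in $[\nu/2,\nu]$, it is likely that
\[
\max_jw_j\le\sqrt t\,(\log t)^2\qquad\text{and}\qquad\sum_jw_j\ge t\,(\log t)^{-14}.
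\]
\end{lemma}
\begin{proof}
Let $\cP^j$ be defined as $\cP$, but without the trap $Y^j$. Removing this trap increases $H_0$ by at least $w_j$. By Jensen's inequality again, the increase is at most $\gamma\cP^j[L(X,Y^j)]$. For any fixed path $x$ and any starting point of $Y$, \eqref{heat} and \eqref{khas} show that $\exp(cL(x,Y)/\sqrt t)$ has mean at most $2$. By Mecke's formula and Jensen's inequality, the expected number of $j$ with $w_j>\sqrt t(\log t)^2$ is thus at most $CRe^{-c(\log t)^2}$. This proves the first bound.

For the second bound, set $T:=\lceil(\log t)^3\rceil$ and $b:=(\log t)^{-10}$. Cut $[R,t]$ into windows $[a,a+T]$, discarding the incomplete one. Call a trap \emph{regular} in a window if it jumps at most $2\rho T$ times there, and its jumps there are at least $b$ apart. A given trap is regular with probability $1-o(1)$.

For $|x|\le R$, the number of regular traps with $Y_a<x<Y_{a+T}$ is Poisson with mean at least $c\sqrt T$. The same holds with the inequalities reversed. By a union bound, it is likely that for every window and every $|x|\le R$ there are two regular traps $Y,Y'$ with
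\[
Y_a<x<Y_{a+T}\qquad\text{and}\qquad Y'_a>x>Y'_{a+T}.
\]
Assume this and \eqref{occupation}, and fix such a pair for each window and each $x$. Any path with $X_a=x$ changes order with $Y$ or with $Y'$ during the window. Almost surely it does not jump at the same time as a trap. So it shares a site with one of these two traps during an interval whose endpoints are jump times, of the path or of that trap, inside the window.

By \eqref{occupation}, $H_0\ge-\kappa t-\gamma t\log t$. An exponential bound on the Poisson number of jumps then shows that, with $\cP$-probability at least $1/2$, the walk jumps at most $(\gamma+1)t\log t$ times. In that case at least half of the windows contain at most $C(\log t)^4$ jumps.

Now cut time into cells of length $1/\lceil\log t\rceil$. Condition $\cP$ on $X_R$, and on the number and the successive directions of the jumps in each cell. This determines whether the path stays in the strip, and it determines the pair $Y,Y'$ attached to each window. The jump times in different cells are conditionally independent. By \eqref{occupation}, in each cell they have density at most $e^\gamma$ with respect to uniform order statistics.

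Consider a window with at most $C(\log t)^4$ jumps. The conditional probability that one of them is within $b$ of another one, or of a jump of $Y$ or $Y'$, is at most
\[
C\big((\log t)^8+T(\log t)^4\big)\,b\log t=o(1).
\]
Otherwise the walk spends at least $b$ units of time with a trap in this window. We conclude that $\sum_jw_j\ge c\,bt/T\ge t(\log t)^{-14}$ for large $t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:anti}]
Fix $k\ge1$, and set $\delta:=k^{-2}R^{-1/2}$. Remove each trap independently with probability $\delta$, and repeat this operation. Let $H^{(i)}$ be the value of $H_0$ after $i$ rounds. It is nondecreasing in $i$.

Given the traps present before a round, the sum of the $w_j$ over the removed traps has mean $\delta\sum_jw_j$ and variance at most $\delta(\max_jw_j)\sum_jw_j$. On the event of Lemma~\ref{lem:collisions}, the ratio of this variance to the squared mean is at most $k^2\sqrt{R/t}\,(\log t)^{16}$, which tends to zero. So it is likely that for all $i<k$,
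\[
H^{(i+1)}-H^{(i)}\ge\tfrac12\,\delta t(\log t)^{-14}>D.
\]
The last inequality holds for large $t$ because $R^{3/2}\sim t(\log t)^{-33/2}$. On this event, at most one of $H^{(0)},\dots,H^{(k-1)}$ lies in any given interval $[u-D,u]$.

After $i$ rounds, the number of traps is Poisson with mean $\nu(4R+1)(1-\delta)^i$. Given this number, their paths are i.i.d., with a law that does not depend on $i$. So for $i<k$, the laws of $H^{(i)}$ and $H_0$ are within $Ck\delta\sqrt R=C/k$ in total variation. Summing over $i<k$, we get, uniformly in $u$,
\[
k\Big(\bP(u-D\le H_0\le u)-\frac Ck\Big)\le1+o(1).
\]
Since $k$ is arbitrary, the proposition follows.
\end{proof}

\end{document}
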